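\documentclass{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Lt}{\widetilde\Lambda}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\e{\epsilon}
\def\l{\lambda}
\def\r{\rho}
\def\s{\sigma}
\def\th{\theta}
\def\om{\omega}
\def\Om{\Omega}
\def\de{\partial}

\begin{document}

\pagestyle{plain}
\title{A lower bound for the Weyl remainder\\ of every smooth convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Om\subset\R^2$ be a bounded convex domain whose boundary is smooth and has positive curvature $\varkappa$. Let $u_j$ be a real orthonormal basis of Dirichlet eigenfunctions,
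\[
\Delta u_j=-\l_j^2u_j \ \text{ in }\Om,\qquad u_j=0\ \text{ on }\de\Om,\qquad 0<\l_1\le\l_2\le\cdots .
\]
The Weyl remainder $R$ is defined by
\[
N(x)=\#\{j:\l_j\le x\}=\frac{|\Om|}{4\pi}x^2-\frac{|\de\Om|}{4\pi}x+R(x).
\]
Our main result is that $R$ is never much smaller than $x^{1/2}$.

\begin{thm}\label{main}
For every such domain and every $a<1/2$,
\[
\frac1\l\int_\l^{2\l}|R(x)|\,dx\ge \l^a\qquad\text{for all sufficiently large }\l .
\]
Moreover, $\limsup x^{-a}R(x)=+\infty$ and $\liminf x^{-a}R(x)=-\infty$ as $x\to\infty$.
\end{thm}

The model for this statement is the bound of Hardy \cite{Ha} and Landau in the circle problem, which says that the remainder of a square is not $o(x^{1/2})$. The point of Theorem \ref{main} is that the same exponent occurs with no hypothesis on the billiard flow.

In the direction of upper bounds, $R=O(x)$ always \cite{Se}, and $R=o(x)$ if the periodic orbits have measure zero \cite{I}. For the disk, $R=O(x^{2/3})$ \cite{CdV}, with improvements in \cite{GMWW} and later work. Lower bounds of order $x^{1/2}$ were proved by Sarnak \cite{Sa} for closed surfaces, and by Eswarathasan, Polterovich and Toth \cite{EPT} for billiards such as ellipses and domains of constant width. Both results assume a one-parameter family of periodic orbits. A generic convex table has no such family \cite{PS}, and a nondegenerate orbit contributes only a bounded term to $R$ \cite{GM}. To our knowledge it was not known, for a general convex table, whether $R$ is even unbounded.

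The large oscillations come from the inscribed polygons. Marvisi and Melrose \cite{MM} showed that the closed orbits with $n$ reflections and winding number one have lengths
\begin{equation}\label{MMexp}
|\de\Om|-c_1n^{-2}-c_2n^{-4}-\cdots,\qquad c_1=\frac1{24}\Big(\int_{\de\Om}\varkappa^{2/3}ds\Big)^3,
\end{equation}
in the sense of an asymptotic series that is the same for all these orbits. They proved that the $c_j$ are spectral invariants under a \emph{non-coincidence condition}: the perimeter must not be a limit from below of lengths of closed orbits of higher winding number. This condition holds near the disk (see \cite{HZ}). In general, different orbits can cancel in the wave trace to high order \cite{KV}. Our proof makes the condition unnecessary.

\begin{thm}\label{inv}
Two smooth convex plane domains with positive curvature and the same Dirichlet spectrum have the same Marvisi--Melrose invariants $c_1,c_2,\dots$.
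\end{thm}

The method comes from the work of Colin de Verdi\`ere, Guillemin and Jerison \cite{CGJ} on the wave trace of the disk just to the right of the perimeter. They treat the eigenvalues as a symbol in the two quantum numbers, with estimates that stay uniform as the rays become tangent to the boundary. Poisson summation then separates the contributions of all the polygons at once. We carry this out for a general table, to the left of the perimeter. At frequency $\l$, the polygons with about $\l^\e$ sides cannot be told apart from a one-parameter family, and they contribute $\l^{1/2-2\e}$ to $R$. A quantitative Sard theorem shows that for most numbers of sides no other orbit interferes.

\section{Outline of the Proof}

Dilate so that $|\de\Om|=2\pi$, and place the origin in $\Om$. Let $x(s)$ be the counterclockwise arclength parametrization of $\de\Om$, with unit tangent $\mathbf t$ and outward normal $\nu$. Put $p=x\cdot\nu>0$. A point $X=(s,\s)$, with $\s=\cos\th$ and $0<\th<\pi$, represents the chord that leaves $x(s)$ in the direction
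\[
\om(s,\s)=\s\,\mathbf t(s)-\sin\th\,\nu(s).
\]
The billiard map is $\b(s,\s)=(s',\s')$, $\s'=\cos\th'$. The length of the chord is $d\approx\sin\th$. As a function of $(s,s')$ it satisfies
\begin{equation}\label{gen}
\de_sd=-\s,\qquad \de_{s'}d=\s',\qquad \de_s\de_{s'}d=\sin\th\sin\th'/d .
\end{equation}
We write $d_n=d+d\circ\b+\dots+d\circ\b^{n-1}$, with $d_0=0$.

The next statement is the interpolating Hamiltonian theorem of Melrose \cite{M} and Marvisi--Melrose \cite[\S3]{MM}, written in the action-angle variables of that Hamiltonian.

\begin{prop}\label{normal}
There is a function $S(s,I)$, smooth for $s\in\R$ and $I\le1$ near $1$, with
\[
S(s,1)=s,\qquad S(s+2\pi,I)=S(s,I)+2\pi I,\qquad \de_s\de_IS>0,
\]
and with the following property. In the symplectic coordinates $(\phi,I)$ defined by $\s=\de_sS$, $\phi=\de_IS$,
\[
\b(\phi,I)=(\phi+\a(I),I)+O(y^\infty),\qquad y=(1-I)^{1/2}.
\]
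Here $\a/y$ is a smooth positive function of $I$, and the error estimate may be differentiated.
\end{prop}

Note that $\sin\th/y$ is also smooth and positive. Define
\[
G(I)=\int_I^1\a,\qquad \a(I_{n,k})=\frac{2\pi k}n,\qquad L_{n,k}=nG(I_{n,k})+2\pi kI_{n,k}
\]
for $k/n$ small and positive, and put $L_n=L_{n,1}$. Then $L_n$ is a smooth function of $n^{-2}$, and its Taylor series is \eqref{MMexp} (see \eqref{action} below). Since $dL_n/dn=G(I_{n,1})$,
\begin{equation}\label{gaps}
L_{n+1}-L_n\approx n^{-3},\qquad L_n\uparrow2\pi .
\end{equation}

Fix a small $\e>0$. For large $\l$ and $\l\le\mu\le2\l$, put
\[
Q=\l^\e,\qquad \tau=\log Q,\qquad z=\mu+i\tau,\qquad h=1/\mu .
\]
Implied constants may depend on $\Om$ and $\e$. We write $O_*(Y)$ for $O(Q^CY)$, where \emph{the exponent $C$ does not depend on $\e$}. For operators this refers to the norm on $L^2(\de\Om)$. We take $\e$ so small that all the factors $Q^C$ that occur are at most $\l^{1/100}$.

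Fix $\chi\in C_0^\infty(1,2)$ with $\chi\ge0$ and $\int\chi=1$. We study a smoothed density of eigenvalues and its Fourier transform,
\[
\r(\mu)=\frac{4\tau}\pi\sum_{\l_j\le4\l}\frac{\l_j^2}{|\l_j^2-z^2|^2},\qquad
\T(t)=\int\chi(\mu/\l)e^{-it\mu}\Big(\r(\mu)-\frac{|\Om|\mu}{2\pi}\Big)d\mu .
\]
Both theorems follow from

\begin{thm}\label{est}
There is a set $E$, covered by $O(Q^{3/4})$ intervals of length $Q^{-4}$, such that for $t\in[\pi,2\pi]\setminus E$:

a) if $t=L_q$ with $Q\le q\le2Q$, then $|\T(t)|\gtrsim\l^{3/2}Q^{-9}$;

b) if $|t-L_n|\ge\l^{-1/2}$ for all $n$, then $\T(t)=O_*(\l^{7/5})$.
\end{thm}

To prove it, we express $\r$ through the Dirichlet-to-Neumann map. Let $\Lambda f=\de_\nu v$, where $(\Delta+z^2)v=0$ in $\Om$ and $v=f$ on $\de\Om$. Let $\Pi$ be the orthogonal projection onto the span of the $e^{ims}$ with $|m|\le4\l$, and put $\Lt=\Pi\Lambda$. We quantize by
\[
\Op(b)f(s)=\sum_m b(s,hm)\hat f(m)e^{ims}.
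\]
For real $b$ supported in $|\s|<1$, set
\[
\r[b]=-\frac1{\pi\mu}\im\Tr\big(\Lt\Op(pb)\big),\qquad W[b]=\frac\mu{2\pi^2}\iint p\,b\sin\th\,ds\,d\s .
\]

The angles are divided into three ranges at
\[
y_0=\l^{-1/5},\qquad y_1=Q^{-\g}.
\]
The constant $\g\in(0,1)$ is independent of $\e$ and is fixed in Section \ref{trans}. Let $g$ be smooth, with $0\le g\le1$, $g=1$ on $(-\infty,1]$ and $g=0$ on $[4,\infty)$. Let $\eta_0(s,\s)$ be the even function of $\s$ that equals $1$ for $\s\ge1$, equals $g(y^2/y_0^2)$ just below $\s=1$, and vanishes elsewhere in $\s\ge0$. Put
\[
\eta=1-\eta_0^2=\eta^++\eta^-+\eta^\flat .
\]
Here $\eta^+=\eta\,g(y^2/y_1^2)$ is a function of $I$ supported near $\s=1$, and $\eta^-(s,\s)=\eta^+(s,-\s)$. Thus $\sin\th\gtrsim y_1$ on the support of $\eta^\flat$.

\begin{prop}\label{bdry}
$\r=\r[\eta]+\r_0+O_*(\l^{2/5})$, where $\r_0(\mu)\ge0$.
\end{prop}

\begin{prop}\label{tang}
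There are coefficients $a_{n,k}$, independent of $\mu$, such that
\[
\r[\eta^\pm]=W[\eta^\pm]+\mu^{1/2}\re\sum_{n,k\ge1}a_{n,k}e^{i\mu L_{n,k}}+O_*(\l^{2/5}).
\]
They vanish unless $k/n\lesssim y_1$. They satisfy $\sum|a_{n,k}|\lesssim1$, and $|a_{q,1}|\approx q^{-2}Q^{-L_q}$ for $Q\le q\le2Q$.
\end{prop}

\begin{prop}\label{far}
$\r[\eta^\flat]=W[\eta^\flat]+\r_1+O_*(1)$, and there is a set $E$ as in Theorem \ref{est} such that
\[
\int\chi(\mu/\l)e^{-it\mu}\r_1(\mu)\,d\mu=O_*(\l)\qquad\text{for $t=0$ and for }t\in[\pi,2\pi]\setminus E .
\]
\end{prop}

The term $\r_0$ contains the gliding rays. We never compute it. Since it is nonnegative, its size can be read off from Weyl's law.

In Section \ref{ibp} we deduce the three theorems from these propositions. Proposition \ref{bdry} is proved in Section \ref{red}, Proposition \ref{tang} in Section \ref{near}, and Proposition \ref{far} in Section \ref{trans}. The last section compares the result with earlier work.

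\section{Integration by Parts}\label{ibp}

We first relate $\T$ to $R$. We use the bound $R(x)=O(1+x)$ of \cite{Se}, which gives $N(x+1)-N(x)\lesssim1+x$.

\begin{lem}\label{TR}
We have $\r\lesssim\l$ and $\T(0)=O_*(\l)$. For all real $t$,
\[
|\T(t)|\lesssim\int_\l^{2\l}|R(x)|\,dx+O_*(\l).
\]
\end{lem}

\begin{proof}
Let $P(x)=\pi^{-1}\tau/(x^2+\tau^2)$. For $\l_j\le4\l$,
\[
4\l_j^2/|\l_j+z|^2=1+O\big((|\l_j-\mu|+\tau)/\l\big).
\]
Hence $\r(\mu)=\int_0^{4\l}P(\mu-x)\,dN(x)+O(\tau\log\l)$, and in particular $\r\lesssim\l$. Insert the definition of $R$ and integrate by parts to obtain
\[
\r(\mu)-\frac{|\Om|\mu}{2\pi}=\int_0^{4\l}P'(\mu-x)R(x)\,dx+O_*(1).
\]
We have $\|P'\|_{L^1}\lesssim1$. Also $P'(\mu-x)=O(\tau\l^{-3})$ when $\chi(\mu/\l)\ne0$ and $x\notin[\l,2\l]$. This gives the last assertion. For $t=0$, move the derivative from $P$ to $\chi(\mu/\l)$ and use $R=O(\l)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est}]
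Since $\int p\,ds=2|\Om|$ and $\int_{-1}^1\sin\th\,d\s=\pi/2$,
\[
W[\eta]=\frac{|\Om|\mu}{2\pi}+O(\l y_0^3),\qquad \l y_0^3=\l^{2/5}.
\]
The three propositions therefore give
\begin{equation}\label{formula}
\r-\frac{|\Om|\mu}{2\pi}=2\mu^{1/2}\re\sum a_{n,k}e^{i\mu L_{n,k}}+\r_0+\r_1+O_*(\l^{2/5}).
\end{equation}
One integration by parts shows that
\begin{equation}\label{once}
\Big|\int\chi(\mu/\l)\mu^{1/2}e^{i\mu L}\,d\mu\Big|\lesssim\l^{1/2}/|L| .
\end{equation}
For the terms present in \eqref{formula} we have $L_{n,k}\ge2\pi kI_{n,k}\ge3\pi k/2$.

Integrate \eqref{formula} against $\chi(\mu/\l)$. By Lemma \ref{TR}, \eqref{once} and Proposition \ref{far},
\[
\int\chi(\mu/\l)\r_0(\mu)\,d\mu=O_*(\l^{7/5}).
\]
Because $\r_0\ge0$, the same bound holds with a factor $e^{-it\mu}$ in the integral.

Now let $t\in[\pi,2\pi]\setminus E$. By \eqref{once}, the terms with $k\ge2$ and all the complex conjugate terms contribute $O(\l^{1/2})$. Thus
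\[
\T(t)=\sum_na_{n,1}\int\chi(\mu/\l)\mu^{1/2}e^{i\mu(L_n-t)}\,d\mu+O_*(\l^{7/5}).
\]
Part (b) follows from \eqref{once}. In part (a), \eqref{gaps} gives $|L_n-L_q|\gtrsim Q^{-3}$ for $n\ne q$, so these terms contribute $O_*(\l^{1/2})$. The term $n=q$ has modulus $\gtrsim\l^{3/2}Q^{-2-2\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{gaps}, only $O(Q^{3/4})$ of the numbers $L_q$ with $Q\le q\le2Q$ lie in $E$. Choose one that does not. Theorem \ref{est}(a) and Lemma \ref{TR} give
\[
\int_\l^{2\l}|R|\gtrsim\l^{3/2-9\e}.
\]
Since $\e$ is arbitrarily small, the first assertion follows.

The heat trace expansion \cite{MS},
\[
\sum e^{-\l_j^2/\l^2}=\frac{|\Om|\l^2}{4\pi}-\frac{|\de\Om|\l}{8\sqrt\pi}+O(1),
\]
says that $\int_0^\infty R(x)\,xe^{-x^2/\l^2}dx=O(\l^2)$. Suppose that $R$ or $-R$ is at most $C(1+x)^a$, with $0<a<1/2$. Then $\int_0^\infty|R(x)|\,xe^{-x^2/\l^2}dx=O(\l^{2+a})$. This contradicts the first assertion for an exponent between $a$ and $1/2$.
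\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Mark the objects attached to the second domain with a prime. By the heat trace the two domains have the same area and perimeter, so $\T=\T'$. For all but $O(Q^{3/4})$ integers $q\in[Q,2Q]$ we have $L_q\notin E\cup E'$. For such $q$, apply part (a) of Theorem \ref{est} to $\Om$ and part (b) to $\Om'$. This produces $n=n(q)$ with
\begin{equation}\label{match}
|L_q-L'_n|<\l^{-1/2}=Q^{-1/(2\e)} .
\end{equation}
By \eqref{MMexp}, $(2\pi-L_q)^{-1/2}=c_1^{-1/2}q+O(1/q)$, and similarly for $L_n'$. Hence
\[
n(q)=(c_1'/c_1)^{1/2}q+O(1/Q).
\]
There are two consecutive values of $q$ for which this holds. Letting $\l\to\infty$, we see that $(c_1'/c_1)^{1/2}$ is an integer. By symmetry so is its reciprocal. Thus $c_1=c_1'$ and $n(q)=q$. Now \eqref{match} holds with $n=q$ for arbitrarily large $q$, so $c_j=c_j'$ whenever $2j<1/(2\e)$. Let $\e\to0$.
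\end{proof}

\section{Reduction to the boundary}\label{red}

Let $\psi_j=\de_\nu u_j$. Rellich's identity \cite{Re} states that $\langle p\psi_j,\psi_j\rangle=2\l_j^2$, so
\begin{equation}\label{rell}
\r(\mu)=\frac{2\tau}\pi\sum_{\l_j\le4\l}\frac{\langle p\psi_j,\psi_j\rangle}{|\l_j^2-z^2|^2}.
\end{equation}
If $v$ is the solution in the definition of $\Lambda f$, Green's formula gives
\[
\langle\Lambda f,f\rangle=\|\nabla v\|^2-z^2\|v\|^2,\qquad (z^2-\l_j^2)\langle v,u_j\rangle=\langle f,\psi_j\rangle .
\]
Therefore
\begin{equation}\label{imag}
-\im\langle\Lambda f,f\rangle=2\mu\tau\|v\|^2=2\mu\tau\sum_j\frac{|\langle f,\psi_j\rangle|^2}{|\l_j^2-z^2|^2}.
\end{equation}

\begin{lem}\label{apriori}
For any $z=\mu+i\tau$ with $1\le\tau\le\mu$, we have $\|\Lambda f\|\lesssim\|\de_sf\|+\mu\|f\|$.
\end{lem}

\begin{proof}
Multiply the equation by $x\cdot\nabla\bar v$, integrate over $\Om$, and take real parts. Since $p$ is bounded below,
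\[
\|\Lambda f\|^2\lesssim\|\de_sf\|^2+\mu^2\|f\|^2+\mu^2\|v\|^2+\mu\tau\|v\|\,\|\nabla v\| .
\]
The imaginary and real parts of $\langle\Lambda f,f\rangle$ give
\[
\mu\tau\|v\|^2\le\|\Lambda f\|\,\|f\|,\qquad \|\nabla v\|^2\lesssim(\mu/\tau)\|\Lambda f\|\,\|f\| .
\]
So the last two terms are $O(\mu\|\Lambda f\|\,\|f\|)$, and the lemma follows.
\end{proof}

The operator $\Lambda$ equals its transpose. Hence $\Lt$ extends to $L^2(\de\Om)$, and
\begin{equation}\label{norm}
\|\Lt\|\lesssim\l,\qquad |\Tr(\Lt Y)|\lesssim\l^2\|Y\|
\end{equation}
for every bounded operator $Y$. The second bound holds because $\Pi$ has rank $O(\l)$.

Next use \eqref{imag} and Lemma \ref{apriori} at the point $x+ix$, where $x\ge4\l$, with $f=e^{ims}$ and $|m|\le4\l$. This gives
\[
\sum_{x\le\l_j\le2x}\l_j^{-4}|\langle f,\psi_j\rangle|^2\lesssim1/x .
\]
Summing over $m$ and over dyadic $x$, we obtain
\begin{equation}\label{tail}
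\sum_{\l_j>4\l}\l_j^{-4}\|\Pi\psi_j\|^2\lesssim1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{bdry}]
Since $1-I$ is a smooth positive multiple of $1-\s$, all our cutoffs satisfy $|\de_s^j\de_\s^lb|\lesssim y_0^{-2l}$. For such symbols, expansion in Fourier series in $s$ shows that $\Op(b)$ is bounded, and that
\[
\Op(a)\Op(b)-\Op(ab)\qquad\text{and}\qquad\Op(b)^*-\Op(\bar b)
\]
are $O(hy_0^{-2})=O(\l^{-3/5})$. It also shows that $(1-\Pi)\Op(p\eta)=O(\l^{-\infty})$.

Let $B$ be the self-adjoint part of $\Pi\Op(p\eta)\Pi$. Then
\[
B=\Op(p\eta)+O(\l^{-3/5}),\qquad p=B+\Op(\eta_0)^*\,p\,\Op(\eta_0)+O(\l^{-3/5}).
\]
Insert the second formula in \eqref{rell}. The middle term gives a nonnegative function $\r_0$. The error gives $O(\l^{-3/5}\r)=O(\l^{2/5})$.

In the term containing $B$, we may extend the sum to all $j$ at a cost $O(\tau)$, by \eqref{tail}. By \eqref{imag} and the spectral theorem for $B$, the full sum is $-(\pi\mu)^{-1}\im\Tr(\Lt B)$. By \eqref{norm}, this is $\r[\eta]+O(\l^{2/5})$.
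\end{proof}

\section{Asymptotics of $\Lambda$ near tangential directions}\label{near}

We prove Proposition \ref{tang} for $\eta^+$. Reversing the orientation of $\de\Om$ gives the same formula for $\eta^-$. Throughout this section $y_0\le y\le2y_1$. Errors $O(y^\infty)$ are therefore $O(\l^{-\infty})$.

Fix $I$, and regard $\s=\de_sS$, $\th$, $\phi$ and $\om$ as functions of $s$. Let $x(b(s))$ be the far end of the chord, where $b(s)-s\approx y$. By \eqref{gen} and Proposition \ref{normal}, the differential in $(s,I)$ of
\[
d(s,b)-S(b,I)+S(s,I)
\]
is $-\a\,dI+O(y^\infty)$. This function tends to $0$ as $I\to1$. Hence
\begin{equation}\label{action}
d(s,b)=S(b,I)-S(s,I)+G(I)+O(y^\infty).
\end{equation}
The function $u=S-I\de_IS$ is periodic in $s$, and \eqref{action} may be rewritten as
\begin{equation}\label{cobound}
d(s,b)=u(b,I)-u(s,I)+\ell(I)+O(y^\infty),\qquad \ell=I\a+G\approx y .
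\end{equation}

For $m\in\Z$ with $I=hm$ in the support of $\eta^+$, define periodic functions
\[
e_m=Ae^{i\mu S},\qquad e_m^*=\frac{\de_s\phi}{2\pi A}\,e^{i\mu S},\qquad
A=\Big(\frac{y\,\de_s\phi}{\sin\th}\Big)^{1/2}e^{-\tau u}.
\]
Each derivative of $A^{\pm1}$ in $(s,I)$ is $O_*(1)$. Put
\[
\xi=\xi(I)=e^{i\mu G(I)-\tau\ell(I)} .
\]

\begin{lem}\label{quasi}
In $L^2(\de\Om)$,
\[
\Lt e_m=-i\mu\,\frac{1+i\xi}{1-i\xi}\,\sin\th\;e_m+O_*(y^{-4}).
\]
\end{lem}

\begin{proof}
Let $\om^\perp$ be $\om$ rotated by $\pi/2$. Then $\de_s\om=\kappa\,\om^\perp$, where $\kappa=\varkappa+\de_s\th\approx1$. The function
\[
v(x)=e^{-i\pi/4}\Big(\frac\mu{2\pi}\Big)^{1/2}\int_0^{2\pi}e^{iz(x-x(s))\cdot\om(s)}\,(\kappa\sin\th)^{1/2}\,e_m(s)\,ds
\]
solves $(\Delta+z^2)v=0$ exactly. We evaluate it at $x=x(s')$, placing the factors that involve $\tau$ in the amplitude. The phase is $\mu\Phi$, where
\[
\Phi=(x(s')-x(s))\cdot\om(s)+S(s,I),\qquad \de_s\Phi=\kappa D,\qquad D=(x(s')-x(s))\cdot\om^\perp(s).
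\]

By strict convexity, $|D|$ is bounded below when $s'$ is away from $s$. When $s'$ is near $s$, the function $s'\mapsto D$ has second derivative $\approx1$ and vanishes at $s$ and at $b(s)$. Thus
\[
D=(s'-s)(s'-b(s))D_1,
\]
where $D_1\approx1$ has bounded derivatives. There are two critical points, at distance $\approx y$ from each other. At them,
\[
\de_s^2\Phi=\kappa\sin\th\quad(s=s'),\qquad \de_s^2\Phi=-\kappa\,b'(s)\sin\th'\quad(b(s)=s').
\]
The second value comes from differentiating $D=0$ along $s'=b(s)$.

On $|s-s'|\lesssim y$, rescaling $s-s'$ by $y$ gives a uniformly nondegenerate stationary phase integral with large parameter
\[
K=\mu y^3\ge\l^{2/5}.
\]
On $|s-s'|\approx r\gg y$ we have $|\de_s\Phi|\approx r^2$ and $\de_s^l\Phi=O(r^{3-l})$, so each integration by parts gains $(\mu r^3)^{-1}$. Consequently, with $s=b^{-1}(s')$,
\[
v(x(s'))=e_m(s')-i\Big(\frac{\sin\th}{b'(s)\sin\th'}\Big)^{1/2}e^{izd(s,s')}e_m(s)+O_*(K^{-1}).
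\]
By Proposition \ref{normal}, $b'(s)\,\de_s\phi(s')=\de_s\phi(s)+O(y^\infty)$, and $\th'=\th(s')+O(y^\infty)$. Together with \eqref{action} and \eqref{cobound}, this shows that the second term is $-i\xi e_m(s')+O(\l^{-\infty})$.

The normal derivative inserts the factor $iz\,\om(s)\cdot\nu(s')$. It equals $-iz\sin\th$ at the first critical point and $iz\sin\th'$ at the second. Therefore, on $\de\Om$,
\[
v=(1-i\xi)e_m+O_*(K^{-1}),\qquad \de_\nu v=-i\mu(1+i\xi)\sin\th\;e_m+O_*(\l K^{-1}).
\]
Now $\Lt v=\Pi\de_\nu v$, and $(1-\Pi)(\sin\th\,e_m)=O(\l^{-\infty})$. Use \eqref{norm} and divide by $1-i\xi$, whose modulus is at least $1-e^{-\tau\ell}\gtrsim y$. The error is $O_*(\l K^{-1}y^{-1})=O_*(y^{-4})$.
\end{proof}

\begin{lem}\label{complete}
The operator $Bf=\sum_m\eta^+(hm)\langle f,e_m^*\rangle e_m$ satisfies
\[
B=\Op(\eta^+)+O_*(\l^{-3/5}).
\]
\end{lem}

\begin{proof}
Split $\eta^+$ smoothly into pieces on which $y$ is of a fixed dyadic size, and let $\eta_y(I)$ be one of them. By Poisson summation, the kernel of the corresponding part of $B$ is the periodization in $s'$ of
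\[
\frac\mu{2\pi}\int e^{i\mu(S(s,I)-S(s',I))}\,\eta_y(I)\,\frac{A(s,I)}{A(s',I)}\,\de_s\phi(s',I)\,dI .
\]
Write $S(s,I)-S(s',I)=(s-s')\tilde\s$. Then $\tilde\s$ is an average of values of $\de_sS$. Hence $\de_I\tilde\s\approx1$, while $1-\tilde\s$ and its derivatives in $(s,s')$ are $O(y^2)$, uniformly on $\R^2$.

Take $\tilde\s$ as the variable of integration. The new amplitude $a(s,s',\tilde\s)$ is supported where $1-\tilde\s\approx y^2$. It satisfies
\[
\de_{s'}\de_{\tilde\s}^la=O_*(y^{-2l})\quad(l\le3),\qquad a(s,s,\s)=\eta_y(I(s,\s)).
\]
The amplitude $a(s,s,\s)$ gives exactly $\Op(\eta_y)$. After three integrations by parts in $\tilde\s$, the kernel of the difference is
\[
O_*\Big(\mu y^2|s-s'|\,(1+\mu y^2|s-s'|)^{-3}\Big).
\]
By Schur's test its norm is $O_*(hy^{-2})$. Now sum over dyadic $y\gtrsim y_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tang}]
Lemma \ref{complete} gives $\Op(p\eta^+)=Bp+O_*(\l^{-3/5})$. By \eqref{norm},
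\[
\Tr\big(\Lt\Op(p\eta^+)\big)=\sum_m\eta^+(hm)\langle\Lt e_m,p\,e_m^*\rangle+O_*(\l^{7/5}).
\]
There are $O(\l y^2)$ indices $m$ for each dyadic size of $y$. So the errors in Lemma \ref{quasi} add up to $O_*(\l y_0^{-2})=O_*(\l^{7/5})$. Put
\[
w(I)=\langle\sin\th\,e_m,p\,e_m^*\rangle=\frac1{2\pi}\int_0^{2\pi}p\sin\th\,d\phi .
\]
The last expression defines $w$ for all $I$, and $w/y$ is smooth and positive. We obtain
\begin{equation}\label{lattice}
\r[\eta^+]=\frac1\pi\sum_m(\eta^+w)(hm)\,\re\Big(1+2\sum_{n\ge1}\big(i\xi(hm)\big)^n\Big)+O_*(\l^{2/5}).
\end{equation}
Since $d\phi\,dI=ds\,d\s$, the term $1$ gives $W[\eta^+]+O(1)$.

For the other terms, apply Poisson summation in $m$ to each dyadic piece $\eta_y$. They become
\[
\frac2\pi\re\sum_{n\ge1}\sum_{k\in\Z}i^n\mu\int\eta_y\,w\,e^{-\tau n\ell}\,e^{i\mu(nG(I)+2\pi kI)}\,dI .
\]
The amplitude, and its derivatives with respect to $y^2\de_I$, are $O(ye^{-cny})$ for some $c>0$. The phase has derivative $\mu(2\pi k-n\a(I))$, and $(y^2\de_I)^j\a=O(y)$.

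Suppose first that $k\le0$, or that $k/n$ is not comparable to $y$. Then
\[
|2\pi k-n\a|\gtrsim|k|+ny .
\]
Each integration by parts gains $(\mu y^2(|k|+ny))^{-1}\lesssim\l^{-2/5}$. These terms sum to $O(\l^{-\infty})$.

If $k/n\approx y$, the only critical point is $I_{n,k}$. It is nondegenerate, since $-\a'\approx1/y$. After rescaling $I$ by $y^2$, the large parameter is $\mu ny^3$. Stationary phase gives the leading term with an error $O(\mu^{-1/2}e^{-cny})$. These errors sum to $O(\mu^{-1/2}y_0^{-1})=O(1)$.

At the critical point, both $nG+2\pi kI$ and $n\ell$ equal $L_{n,k}$. Adding the dyadic pieces, we obtain the stated formula with
\[
a_{n,k}=\frac2\pi\,i^ne^{i\pi/4}\,(\eta^+w)(I_{n,k})\Big(\frac{2\pi}{n|\a'(I_{n,k})|}\Big)^{1/2}Q^{-L_{n,k}} .
\]
Since $y\approx k/n$ at $I_{n,k}$,
\[
|a_{n,k}|\approx\eta^+(I_{n,k})\,k^{3/2}n^{-2}Q^{-L_{n,k}} .
\]
This is summable, because $L_{n,k}\ge3\pi k/2$. Finally, $\eta^+(I_{q,1})=1$ for $Q\le q\le2Q$, because $y_0\ll1/Q\ll y_1$.
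\end{proof}

\section{Asymptotics of $\Lambda$ in transversal directions}\label{trans}

Here we follow up to $O(Q^\g)$ reflections. It is essential that all bounds be polynomial in this number.

\begin{lem}\label{dyn}
Let $T\ge1$, and suppose that $\sin\th\approx r$ at $X$.

a) For $n\le T/r$, we have $\sin\th\approx r$ at $\b^{\pm n}X$. The derivatives of order $j$ of $\b^{\pm n}$ and $d_n$ at $X$ are $O(r^{-C_j})$. The implied constants depend on $T$, but the exponents $C_j$ do not.

b) There is $T'$ such that $d_n(X)>T$ for $n\ge T'/r$.
\end{lem}

\begin{proof}
Suppose first that $r$ is small, depending on $T$. By symmetry assume that $\s$ is near $1$. In the coordinates $(\phi,y/r)$, the map $\b$ differs from the identity by $O(r)$ in every $C^j$ norm, and it changes $y$ by $O(r^\infty)$. By the discrete Gronwall inequality, $O(1/r)$ iterates have bounded derivatives in these coordinates. All the chords have length $\approx r$, with constants independent of $T$. This proves (a) and (b) for small $r$.

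If $r$ is bounded below, (a) follows from compactness. For (b), suppose that $d_n(X)\le T$ with $n$ large. Then some chord has length at most $T/n$. Apply the first case forward and backward from this chord. It shows that all $n$ chords have length $O(T/n)$, so $n\lesssim T/r$.
\end{proof}

Call a function $b(s,\s)$ \emph{tame} if it is supported where $|\s|<1$ and $\sin\th\ge1/(2Q)$, and each of its derivatives is $O_*(1)$. We may regard it as a function of the endpoints $(s,s')$ of the chord. Define
\[
U[b]f(s')=e^{-i\pi/4}\Big(\frac\mu{2\pi}\Big)^{1/2}\int e^{i\mu d(s,s')}\Big(\frac{\sin\th\sin\th'}d\Big)^{1/2}b\,f(s)\,ds .
\]
For tame $a$ and $b$ we have $\Op(a)\Op(b)=\Op(ab)+O_*(h)$, and
\begin{equation}\label{calc}
\begin{gathered}
U[b]^*U[b]=\Op(|b|^2)+O_*(h),\\
U[b]\Op(a)=U[ba]+O_*(h),\qquad \Op(a)U[b]=U[(a\circ\b)b]+O_*(h).
\end{gathered}
\end{equation}
These are the usual composition formulas (see \cite{Z}). For the first, near the diagonal one takes $-\de_sd$ as the variable of integration, with the Jacobian given by \eqref{gen}. Away from the diagonal there is no critical point, because a chord is determined by one endpoint and its direction. The other two are the expansion of a pseudodifferential operator applied to $e^{i\mu d}$ times an amplitude.

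Each formula uses a fixed number of terms of a stationary phase expansion and a fixed number of integrations by parts \cite[\S7.7]{Ho}. The constants are polynomial in finitely many derivatives of $d$, $a$, $b$ and in $1/\de_s\de_{s'}d$. All of these are $O_*(1)$ on the supports, so the errors are $O_*(h)$ as stated.

Let $\eta_1(\s)$ be tame, with $0\le\eta_1\le1$ and $\eta_1=1$ where $\sin\th\ge1/Q$. Put
\[
U=U[\eta_1],\qquad \Gamma_\pm=\Op\big(\eta_1\sin^{\pm1/2}\th\big).
\]
Since $\Op(\eta_1^2)$ is a Fourier multiplier, \eqref{calc} gives $\|U\|\le1+O_*(h)$. Hence $\|U^n\|\lesssim1$ for $n\le Q$.

\begin{lem}\label{step}
If $a$ is tame and $\sin\th\gtrsim y_1$ on its support, then
\[
\Lt\,\Gamma_-\big(\Op(a)+U[ae^{-\tau d}]\big)=-i\mu\,\Pi\,\Gamma_+\big(\Op(a)-U[ae^{-\tau d}]\big)+O_*(1).
\]
\end{lem}

\begin{proof}
Put $b=a\sin^{-1/2}\th$. For $f\in L^2(\de\Om)$, the function
\[
v(x)=\frac\mu{2\pi}\iint e^{iz(x-x(s))\cdot\om(s,\s)}\,b(s,\s)f(s)\,d\s\,ds
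\]
solves $(\Delta+z^2)v=0$. Put $x=x(s')$, and split the kernel smoothly at $|s'-s|\approx Q^{-2}$.

Near the diagonal, $(x(s')-x(s))\cdot\om=(s'-s)\tilde\s$. Here $\tilde\s=\s$ at $s'=s$, and $\de_\s\tilde\s=1+O(1/Q)$. Changing variables to $\tilde\s$ shows that this part is $\Op(b)+O_*(h)$.

Away from the diagonal, integrate in $\th$, using $|d\s|=\sin\th\,d\th$. The phase is $\mu d\cos(\th-\th_0)$, where $\th_0$ is the angle of the chord from $x(s)$ to $x(s')$. Its only critical point in $(0,\pi)$ is $\th_0$. Stationary phase gives the leading kernel
\[
e^{-i\pi/4}\Big(\frac\mu{2\pi d}\Big)^{1/2}e^{izd}\,b\sin\th .
\]
The next term is $h$ times an operator $U[\cdot]$ with tame amplitude, and the remaining kernel is $O_*(h)$ pointwise.

The normal derivative inserts the factor $iz\,\om\cdot\nu(s')$. It equals $-iz\sin\th$ on the diagonal and $iz\sin\th'$ at the critical point. By \eqref{calc}, on $\de\Om$,
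\begin{align*}
v&=\Gamma_-\big(\Op(a)+U[ae^{-\tau d}]\big)f+O_*(h)f,\\
\de_\nu v&=-i\mu\,\Gamma_+\big(\Op(a)-U[ae^{-\tau d}]\big)f+O_*(1)f .
\end{align*}
Now use $\Lt v=\Pi\de_\nu v$ and \eqref{norm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{far}]
Split $\eta^\flat$ into $O(\log Q)$ tame pieces $\eta_r^\flat$, supported where $r\le\sin\th\le4r$, with $r\gtrsim y_1$ dyadic. By Lemma \ref{dyn}(b), there is $n_r\approx1/r$ such that $d_{n_r}\ge1/\e$ on the support of $\eta_r^\flat$.

Let $b$ be tame and supported in the support of $\eta^\flat_r$, and let $n\le n_r$. By Lemma \ref{dyn}(a), the functions $b\circ\b^{-n}$ and $be^{-\tau d_n}$ are tame, uniformly in $n$. Apply \eqref{calc} $n$ times. The errors add, since the powers of $U$ are bounded. Thus
\begin{equation}\label{egorov}
U^n\Op(b)=\Op(b\circ\b^{-n})\,U^n+O_*(h).
\end{equation}

\emph{Step 1: the sum over reflections.} Take $b=p\,\eta_r^\flat\sin^{1/2}\th$, and put
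\[
Y_n=(-1)^nU^n\Op(be^{-\tau d_n}).
\]
Use Lemma \ref{step} with $a=(be^{-\tau d_n})\circ\b^{-n}$, and multiply on the right by $(-U)^n$. By \eqref{calc} and \eqref{egorov},
\[
\Lt\,\Gamma_-(Y_n-Y_{n+1})=-i\mu\,\Pi\,\Gamma_+(Y_n+Y_{n+1})+O_*(1).
\]
Sum over $0\le n<n_r$. We have $Y_{n_r}=O_*(h)$, because $e^{-\tau d_{n_r}}\le\l^{-1}$. Also $\Gamma_-Y_0=\Op(p\eta_r^\flat)+O_*(h)$. Take the trace, recalling that $\Pi$ has rank $O(\l)$, and sum over $r$. The result is
\[
\r[\eta^\flat]=W[\eta^\flat]+\r_1+O_*(1),\qquad
\r_1=\frac2\pi\re\sum_r\sum_{1\le n<n_r}(-1)^n\Tr\big(U^n\Op(b_{r,n})\big),
\]
where $b_{r,n}=p\,\eta_r^\flat\sin\th\;e^{-\tau d_n}$.

\emph{Step 2: nonstationary times.} Write $\b^n(s,\s)=(s_n,\s_n)$, and put
\[
f_1=e^{is_n}-e^{is},\qquad f_2=\s_n-\s,\qquad f_3=d_n-t .
\]
Let $E$ be the set of $t$ such that, for some $r$ and some $1\le n<n_r$,
\begin{equation}\label{bad}
|f_1|+|f_2|+|f_3|\le Q^{-5}
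\end{equation}
at a point of the support of $\eta^\flat_r$. Since $d_n\gtrsim y_1$, the set $E$ contains no $t\le0$. We claim that for $|t|\le2\pi$ with $t\notin E$,
\begin{equation}\label{vanish}
\int\chi(\mu/\l)e^{-it\mu}\Tr\big(U^n\Op(b_{r,n})\big)\,d\mu=O_*(\l).
\end{equation}
Applied to $t$ and $-t$, this gives the required bound for $\r_1$.

We have $b_{r,n}=\sum_{j=1}^3f_jb^{(j)}$, where the functions
\[
b^{(j)}=b_{r,n}\bar f_j\Big/\sum_i|f_i|^2
\]
are tame. In what follows, every operator is unchanged by multiplication on the right by $\Pi$. So an error $O_*(h)$ in norm is an error $O_*(1)$ in the trace.

Let $a=\eta_1e^{is}$ if $j=1$, and $a=\eta_1\s$ if $j=2$. By \eqref{egorov},
\begin{align*}
\Op(a)\,U^n\Op(b^{(j)})&=U^n\Op\big((a\circ\b^n)b^{(j)}\big)+O_*(h),\\
U^n\Op(b^{(j)})\Op(a)&=U^n\Op\big(ab^{(j)}\big)+O_*(h).
\end{align*}
The left sides have the same trace. Hence $\Tr(U^n\Op(f_jb^{(j)}))=O_*(1)$ for $j=1,2$.

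For $j=3$, note that $\de_\mu U=iU[\eta_1d]+U/(2\mu)$ and $\de_\mu\Op(b^{(3)})=O_*(h)$. With \eqref{calc} and \eqref{egorov}, this gives
\[
\de_\mu\Big(e^{-it\mu}\Tr\big(U^n\Op(b^{(3)})\big)\Big)=ie^{-it\mu}\Tr\big(U^n\Op(f_3b^{(3)})\big)+O_*(1).
\]
The trace on the left is $O_*(\l)$. Integrate against $\chi(\mu/\l)$ and integrate by parts. This proves \eqref{vanish}.

\emph{Step 3: the size of $E$.} We use the following case of Yomdin's quantitative Sard theorem \cite{Y}. Let $F$ be a real function on the unit square whose derivatives of order $16$ are bounded by $M\ge1$, and let $0<\delta\le1$. Then the values of $F$ on $\{|\nabla F|\le\delta\}$ are covered by $O((M/\delta)^{2/16})$ intervals of length $\delta$.

The set $\{r\le\sin\th\le4r\}$ consists of at most two rectangles. On them, consider
\[
F=d_n-\s\sin(s_n-s).
\]
By \eqref{gen}, the differential of $d_n$ is $\s_n\,ds_n-\s\,ds$. Therefore
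\[
dF=(\s_n-\s)\,ds_n+\s\big(1-\cos(s_n-s)\big)(ds_n-ds)-\sin(s_n-s)\,d\s .
\]
By Lemma \ref{dyn}(a), the derivatives of $F$ and $s_n$ of order at most $16$ are $O(Q^{C_0\g})$, where $C_0\ge1$ is independent of $\e$ and $\g$. We now fix $\g=1/(8C_0)$.

At a point where \eqref{bad} holds,
\[
|\nabla F|\lesssim Q^{-5+1/8},\qquad |F-t|\lesssim Q^{-5}.
\]
Rescale the rectangles to the unit square, and apply Yomdin's theorem with $\delta=Q^{-4}$ and $M\approx Q^{1/8}$. There are $O(Q^\g)$ pairs $(r,n)$. Hence $E$ is covered by
\[
O\big(Q^{1/8}\,Q^{(4+1/8)/8}\big)=O(Q^{3/4})
\]
intervals of length $Q^{-4}$.
\end{proof}

\section{Final Remarks}

Formula \eqref{lattice} is the counterpart of the lattice sum of \cite{CGJ}. The poles of $(1+i\xi)/(1-i\xi)$ correspond to the quantization rule
\[
\mu\,G(m/\mu)=2\pi(j-\tfrac14),\qquad j=1,2,\dots .
\]
For the unit disk, $I=\cos\th$ and $G=2(\sin\th-\th\cos\th)$, and this is the Debye approximation to the zeros of $J_m$. In \cite{CGJ} the estimates had to reach the first zeros, where Airy functions are needed. We can stop at the angle $\l^{-1/5}$, because the waves at smaller angles have density $O_*(\l^{2/5})$ on average, which is below $\l^{1/2}$. The price is that our argument says nothing about smoothness of the wave trace.

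Several other ingredients have earlier sources. Waves attached to a caustic, like the function $v$ in Lemma \ref{quasi}, go back to Keller and Rubinow \cite{KR} and Lazutkin \cite{L}. The operator $U$ is Bogomolny's transfer operator \cite{B}. Rellich's identity was used to pass to the boundary in \cite{EPT}. The points we have added are the use of polygons whose number of sides grows with the frequency, the control of gliding waves by positivity, and the replacement of the non-coincidence condition by a count of near-critical values.

For the tables treated in \cite{EPT}, the bound there has the exponent $1/2$ itself, and is stronger than ours. We do not obtain this endpoint in general, and we do not expect it to hold. On a generic table the polygons with a fixed number of sides are isolated, so each fixed number of sides eventually stops behaving like a family. On the other hand, the exponent in Theorem \ref{main} cannot exceed $1/2$ if the usual conjecture $R=O(x^{1/2+\e})$ for the disk is true. We have not treated the Neumann condition, for which Rellich's identity is not a positive quadratic form.

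\end{document}
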